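# The Ginzburg–Rallis period and the exterior cube L-function over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the exact formula relating the Ginzburg–Rallis period to $L(\frac12,\Pi,\wedge^3)$ for everywhere unramified cuspidal representations of $\mathrm{PGL}_6$ with geometrically irreducible parameter, over function fields of characteristic large relative to the genus. We also prove the corresponding geometric conjecture of Ben-Zvi–Sakellaridis–Venkatesh on the whole irreducible locus.

## 1. Introduction

Let $G=\mathrm{PGL}_6$, let $U$ be the unipotent radical of the parabolic of type $(2,2,2)$, and let $H=\mathrm{PGL}_2\ltimes U$, with $\mathrm{PGL}_2$ embedded diagonally. The Ginzburg–Rallis period of a cusp form is its integral over the adelic quotient of $H$ against $\psi(\operatorname{tr}u_{12}+\operatorname{tr}u_{23})$. Ginzburg and Rallis [GR] conjectured that $L(\frac12,\Pi,\wedge^3)\ne0$ exactly when this period, or its analogue on an inner form, is nonzero on $\Pi$.

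### Previous results

- Local uniqueness is proved in [JSZ, JLX], and the local dichotomy for tempered representations by Wan [Wan].
- Over number fields, Pollack–Wan–Zydor [PWZ] obtained the implication from the split period to the L-value.
- Wan–Zhang [WZ] computed the unramified local factor and conjectured an exact formula. Its unramified function-field form and a geometric form are cases of the conjectures in [BZSV, §§14, 12.8].
- For the Gross–Prasad period, Chen–Wang [CW] proved the geometric conjecture over $\mathbb C$ on the neutral component of the irreducible locus. They left arithmetic consequences to future work.

To my knowledge, for the Ginzburg–Rallis period the implication from the L-value to the period, the exact formula, and the geometric conjecture were all open, even in the unramified case.

### New results

Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$, with canonical bundle $\Omega$. Put $\mathcal X=\mathrm{Bun}_G$.

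Let $\mathcal Y$ classify, up to twisting by line bundles, a rank 2 bundle $E$ and a filtered bundle $0=V_0\subset V_1\subset V_2\subset V_3=V$ with isomorphisms $V_i/V_{i-1}\cong E\otimes\Omega^{2-i}$. The two successive extension classes lie in $H^1(\operatorname{End}E\otimes\Omega)$. The sum of their traces is a smooth map $\mathrm{ev}:\mathcal Y\to\mathbb A^1$. The stack $\mathcal Y$ is smooth and has two components, given by the parity of $\deg E$. Let $\pi:\mathcal Y\to\mathcal X$ be the projection, and put
$$n=\dim\mathcal X=35(g-1),\qquad d=\dim\mathcal Y=-17(g-1),\qquad r=2^{20(g-1)}.$$
Similarly, let $\mathcal N$ classify bundles with a full flag whose quotients are identified with $\Omega^5,\dots,\mathcal O$. It has dimension $-55(g-1)$ and carries a function $\mathrm{ev}$.

For $C$ over $\mathbb F_q$ and a nontrivial additive character $\psi$, the period of an unramified cusp form $f$ is
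$$\mathsf P(f)=\sum_{y\in\mathcal Y(\mathbb F_q)}\frac{f(\pi(y))\,\psi(\mathrm{ev}(y))}{|\operatorname{Aut}y|}.$$

**Theorem A.** *For every $g\ge2$ there is $p_0(g)$ with the following property. Let $C/\mathbb F_q$ have genus $g$ and characteristic greater than $p_0(g)$. Let $\Pi$ be an everywhere unramified cuspidal representation of $\mathrm{PGL}_6$ whose Langlands parameter is geometrically irreducible. Normalize its spherical vector $f$ so that the average of $f\cdot\psi(-\mathrm{ev})$ over the groupoid $\mathcal N(\mathbb F_q)$ is $1$. Then*
$$|\mathsf P(f)|^2=q^{-72(g-1)}\,L(\tfrac12,\Pi,\wedge^3).$$
*In particular, $L(\frac12,\Pi,\wedge^3)\neq0$ if and only if $\mathsf P(f)\ne0$.*

The hypothesis on the parameter excludes only representations induced from a constant field extension. The bound $p_0(g)$ is not explicit. I prove nothing here about ramified representations or number fields.

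**Theorem B.** *Over $\mathbb C$, the Langlands transform of the Ginzburg–Rallis period sheaf is, on the stack of irreducible $\mathrm{SL}_6$-local systems $\sigma$, a shifted vector bundle of rank $r$. Its sheaf of endomorphisms is the Clifford algebra of $H^1(C,\wedge^3\sigma)$.*

### Method

The key idea comes from [CW]. If the Atiyah class of a period sheaf is a product of two Hecke classes of degree one, then it vanishes. The transform is then locally free, and its rank can be computed at one oper. The Clifford action follows [BZSV, LW].

Chen and Wang use a known computation of a local Plancherel algebra. I know of no such computation here, so §3 proves the needed identities directly. Section 5 adapts the oper computation to the character $\psi$. The passage to Theorem A requires a nonvanishing cup product (§7) and a specialization argument uniform in $\sigma$ (§8), in the spirit of [GaR].

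## 2. Conventions and quoted results

Sheaves are $\overline{\mathbb Q}_\ell$-sheaves or, over $\mathbb C$, D-modules. Fix $\ell=2$ and $\overline{\mathbb Q}_\ell\cong\mathbb C$. Write $\mathbf 1$ for the constant sheaf, $\mathbb D$ for Verdier duality, and $\langle k\rangle=[k](k/2)$. We also write $\psi$ for the Artin–Schreier sheaf or exponential D-module, placed in the same degree as $\mathbf 1$, and for its pullback by $\mathrm{ev}$. Put
$$\mathcal P=\pi_!\psi\langle d\rangle,\qquad \mathcal P_*=\pi_*\psi\langle d\rangle,\qquad \mathrm{can}:\mathcal P\to\mathcal P_*.$$

**Homogeneous form** [La]. Let $\rho:\mathbb A^1\to[\mathbb A^1/\mathbb G_m]$ be the quotient map and $\beta$ the open point. Up to twist, $\rho_!\psi[1]=\beta_*\mathbf 1$ and $\rho_*\psi[1]=\beta_!\mathbf 1$. The natural map between them has as image the skyscraper at the origin, because its Fourier transform is $\beta_!\mathbf 1\to\beta_*\mathbf 1$.

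The group $\mathbb G_m$ acts on $\mathcal Y$ by rescaling the three identifications by $t,1,t^{-1}$. This preserves $\pi$ and scales $\mathrm{ev}$. Hence $\mathcal P_*\cong\mathbb D\mathcal P$. Moreover $\mathcal P$ can be defined using $\beta_*\mathbf 1$ over any $\mathbb Z[1/\ell]$-scheme, compatibly with base change.

**Hecke functors.** The stalk of $T_i\mathcal G$ at $(V,x)$ is the cohomology of $\mathcal G(V')$ over the Grassmannian of modifications $V(-x)\subset V'\subset V$ of colength $i$. Write $T_W$ for the functor attached to a representation $W$ of $\mathrm{SL}_6$. With $M=\wedge^3$ and $\check{\mathfrak g}=\mathfrak{sl}_6$,
$$T_M=T_3\langle9\rangle,\qquad T_1T_5\langle10\rangle=\mathrm{id}\oplus T_{\check{\mathfrak g}}.$$
The representation $M\otimes M$ contains one copy of $\check{\mathfrak g}$ and one invariant line, which is alternating.

**(F) Eigensheaves** [FGV, Ga, La]. Let $\sigma$ be a geometrically irreducible local system of rank 6 with trivial determinant. There is a cuspidal perverse Hecke eigensheaf $\mathcal F_\sigma$ on $\mathcal X$, descended from $\mathrm{Bun}_6$. It is simple on each component, and $\mathbb D\mathcal F_\sigma=\mathcal F_{\sigma^\vee}$. It is the clean extension from a quasi-compact open $\mathcal U$, defined by slope bounds depending only on $g$.

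For $e$ large in terms of $g$, let $\mathcal U'$ classify pairs $(V,\Omega^5\hookrightarrow V)$ with $V$ lying over $\mathcal U$ and $\deg V=30(g-1)+e$. The map $\varrho:\mathcal U'\to\mathcal U$ is smooth and projective onto a component. Its fibres are projective bundles over the Jacobian. Let $\nu$ be the projection to $\mathcal U'$ from the stack of inclusions $V^0\subset V$ of colength $e$ with $V^0\in\mathcal N$. Then
$$\varrho^*\mathcal F_\sigma=\nu_!\big(\mathscr L_\sigma(V/V^0)\otimes\psi\big)\langle5e-20(g-1)\rangle.\tag{2.1}$$
Here $\mathscr L_\sigma$ is Laumon's sheaf, the $S_e$-invariant part of the Springer sheaf of $\sigma^{\boxtimes e}$.

Over $\mathbb F_q$, both $\sigma$ and $\mathcal F_\sigma$ are pure of weight zero [Laf, FGV]. The trace function of $\nu_!(\mathscr L_\sigma\otimes\psi)$ is $q^{5e/2}$ times the Whittaker expansion of $f$ [FGKV]. Therefore
$$\operatorname{tr}(\mathrm{Fr},\mathcal F_\sigma)(V)=(-1)^{\deg V}q^{10(g-1)}f(V).\tag{2.2}$$

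Over $\mathbb C$, let $\mathrm{Loc}$ be the stack of irreducible de Rham $\mathrm{SL}_6$-local systems. It is a smooth connected Deligne–Mumford stack of dimension $2n$. We use four further results.

**(G1)** [GLC] The Langlands equivalence identifies cuspidal D-modules with $\mathrm{QCoh}(\mathrm{Loc})$. The transform restricted to $\mathrm{Loc}$, written $\mathcal G\mapsto\mathcal G^\natural$, is left adjoint to their inclusion. We normalize its shift so that skyscrapers correspond to perverse sheaves. These have full support, since their characteristic cycle is the nilpotent cone.

**(G2)** [CW, §2.1] If $\mathcal G$ is bounded and holonomic on each quasi-compact open, then $\mathcal G^\natural$ is perfect.

**(G3)** [CW, §§2.3–2.4] There is a morphism of Hecke kernels $\mathrm{at}:T_{\check{\mathfrak g}}\to\mathrm{id}[2]$ over $C$. Its value on $\mathcal G$ corresponds, by adjunction along $C$, to the Atiyah class of $\mathcal G^\natural$.

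Chen and Wang write these two results for their own group and period sheaf. Their proofs use no special property of the group, and only the stated hypotheses on $\mathcal G$.

**(G4)** [BD; CW, §4.2] Give $\mathsf D=\mathcal D_{\mathcal X}\otimes K_{\mathcal X}^{-1/2}$ the order filtration. The ring $\mathcal O(\mathrm{Op})$ of functions on opers acts by filtered endomorphisms. Its associated graded $\mathcal O(\mathrm{Hit})$ acts through the Hitchin map. The derived fibre of $\mathsf D$ at an oper is the eigensheaf of an irreducible local system.

The two constructions of eigensheaves agree: $\mathcal F_\sigma^\natural=i_{\sigma*}\mathbb C$. Indeed, the Hecke property forces this perfect complex to be supported at $\sigma$. The inverse transform is exact on such complexes. Finally, $\mathcal F_\sigma$ is simple on each of the six components, which correspond to the characters of $\operatorname{Aut}\sigma=\mu_6$.

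For $\mathcal G$ as in (G2) we obtain natural isomorphisms
$$R\Gamma_c(\mathcal G\otimes\mathcal F_{\sigma^\vee})=\operatorname{RHom}(\mathcal G,\mathcal F_\sigma)^\vee=i_\sigma^*\mathcal G^\natural\cong\operatorname{RHom}(\mathcal F_\sigma,\mathcal G)[2n].\tag{2.3}$$
The last one comes from the Koszul resolution of the skyscraper.

Put $P(\sigma)=R\Gamma_c(\mathcal X,\mathcal P\otimes\mathcal F_\sigma)$ and $\mathcal M=\wedge^3\sigma$. Then
$$H^0(C,\mathcal M)=H^2(C,\mathcal M)=0,\qquad \dim H^1(C,\mathcal M)=40(g-1).\tag{2.4}$$
To see this, note that a nonzero invariant trivector would have zero image under the moment map $M\to\check{\mathfrak g}^*$, by Schur's lemma. The components of the moment map are the Plücker quadrics. So the trivector would be decomposable and would define an invariant 3-plane.

## 3. Hecke operators on the period sheaf

### 3.1. Relevant points

The variety $G/H$ is quasi-affine, since $H$ has no nontrivial characters. Embed it $G\times\mathbb G_m$-equivariantly in a representation, with one component given by the vector $(e_1\wedge e_2)^{\otimes3}\otimes\det^{-1}$.

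Let $\mathcal Z_k$ be the ind-stack of tuples $(V,x_1,\dots,x_k,s)$, where $s$ is a section of the associated $\Omega$-twisted vector bundle with poles allowed at the $x_a$. There is a locally closed immersion $j:\mathcal Y\times C^k\to\mathcal Z_k$. Put $\delta=j_!\psi$ and $\delta_*=j_*\psi$. Hecke functors act on sheaves on $\mathcal Z_k$ by modifying $V$ at $x_a$. They commute with both pushforwards to $\mathcal X\times C^k$ and with the natural map between these pushforwards.

Suppose $s$ takes values in $G/H$ away from the $x_a$. By saturation, $V$ acquires a filtration with quotients $E_i\otimes\Omega^{2-i}$, and the $E_i$ are identified away from the $x_a$. Call the point *relevant* if moreover $E_1\subset E_2\subset E_3$. The formula for $\mathrm{ev}$ makes sense at relevant points. The next argument is the usual one for Whittaker sheaves, due to Frenkel–Gaitsgory–Vilonen.

**Lemma 3.1.** *Let $T$ be a direct summand of a composite of functors $T_i$. Then $T\delta$ has zero stalk at every point that is not relevant. Both maps*
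$$\operatorname{RHom}(T\delta,\delta)\to\operatorname{RHom}(T\delta,\delta_*)\leftarrow\operatorname{RHom}(T\delta_*,\delta_*)$$
*are isomorphisms, and the middle term is $\operatorname{RHom}(j^*T\delta,\psi)$.*

*Proof.* It suffices to treat composites. The stalk at $V$ is the compactly supported cohomology of $\psi(\mathrm{ev}(V'))$ on the variety of chains of modifications from $V$ to a point $V'\in\mathcal Y$. This variety is empty unless $s$ takes values in $G/H$ away from the $x_a$.

Consider the connected group of automorphisms $u$ of $V$ on the disc at $x_a$ that preserve the filtration and act trivially on its quotients. It acts on the chains through a finite-dimensional quotient, and it changes $\mathrm{ev}(V')$ by $\pm\operatorname{res}(\operatorname{tr}u_{12}+\operatorname{tr}u_{23})$. The cohomology vanishes unless this character is trivial. Triviality means that the trace is integral on $\operatorname{Hom}(E_{i+1},E_i)$, that is, $E_i\subset E_{i+1}$.

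On the closure of $\mathcal Y\times C^k$ the section $s$ has no poles. Its distinguished component is the rational section $1$ of $(\det E_1)^{2}\otimes(\det E_2\otimes\det E_3)^{-1}$. At a relevant point, regularity of this section forces $E_1=E_2=E_3$. So $T\delta$ vanishes on the boundary of $\mathcal Y\times C^k$, which gives the first isomorphism. The second follows from the first by Verdier duality and adjunction, applied to $\psi^{-1}$ and the adjoint of $T$. ∎

For $V\in\mathcal Y$, let $O$ be the variety of modifications of colength 3 at $x$ that again lie in $\mathcal Y$. It is an $\mathbb A^3$-bundle over $\mathbb P(E_x)$.

**Lemma 3.2.** *On $\mathcal Y\times C$:*

1. *$j^*T_3\delta=\psi\otimes R\Gamma_c(O)$;*
2. *$j^*T_{\check{\mathfrak g}}\delta\cong\psi[2]$;*
3. *$\psi^{-1}\otimes j^*T_3T_3\delta$ has lisse cohomology, zero above degree 18 and of rank one in degree 18.*

*Proof.* If $V(-x)\subset V''\subset V$ are both relevant, then $\mathrm{ev}(V'')=\mathrm{ev}(V)$. Indeed, a flag can be split compatibly with any subspace, so one local splitting works for both bundles. This proves (1). It also makes the function $\mathrm{ev}$ constant on all chains considered below.

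Now consider chains $V\supset V''\supset V'$ for $T_1T_5$ or $T_3T_3$. By Lemma 3.1 only relevant $V''$ contribute. The colengths of $E_i''\subset E$ are therefore $(1,0,0)$ in the first case, and $(2,1,0)$ or $(1,1,1)$ in the second.

For types $(1,0,0)$ and $(2,1,0)$, the rank 2 bundle of $V'(x)\in\mathcal Y$ contains $E''_3=E$ and has the same degree. So it equals $E$. The subspace $V'(x)/V''$ of $V''(x)/V''$ thus has prescribed graded pieces, of dimensions $(1,0,0)$ or $(2,1,0)$. Such a subspace is unique, so $V'=V(-x)$. The chains form an $\mathbb A^4$-bundle, respectively an $\mathbb A^8$-bundle, over $\mathbb P^1$.

The first bundle has compactly supported cohomology of rank one in degrees 8 and 10, which gives (2). Chains of type $(1,1,1)$ form an $O$-bundle over $O$, of dimension 8. This gives (3). ∎

By Lemmas 3.1 and 3.2(1), integration over $O$ defines
$$c:T_3\delta\to\delta[-8](-4),\qquad\text{equivalently}\qquad c:T_M\delta\to\delta\langle1\rangle.$$
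It exchanges the two components of $\mathcal Y$. Write $c^2=c\circ T_3(c)$.

### 3.2. Two integrals

In the variety of chains $V\supset V''\supset V'$ defining $T_3T_3$, the section $\{V'=V(-x)\}\cong\mathrm{Gr}(3,V_x)$ has codimension 9. Let $\xi$ be a characteristic class on this Grassmannian. Its Gysin image defines a morphism of Hecke kernels
$$\eta_\xi:\mathrm{id}\to T_3T_3[18+\deg\xi].$$
Thus $c^2\eta_\xi\in H^{2+\deg\xi}(\mathcal Y\times C)$.

**Lemma 3.3.** *On each component of $\mathcal Y$ we have $c^2\eta_1\ne0$. For $\xi=c_1(T_{\mathrm{Gr}})$, the class $c^2\eta_\xi$ is nonzero on each component of $\mathcal Y\times\{x\}$.*

*Proof.* Take $E=L_1\oplus L_2$ of either parity and $V=E\otimes(\Omega\oplus\mathcal O\oplus\Omega^{-1})$. Let $\mathbb G_m$ scale $L_2$, and pull back along the resulting map $B\mathbb G_m\times C\to\mathcal Y\times C$. Put $h=c_1(L_2)-c_1(L_1)$, taken equivariantly, and $z=c_1(\Omega)$.

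Here $\mathrm{ev}=0$, so each map $c$ integrates a compactly supported equivariant class over a copy of $O$. We apply the localization formula twice.

The variety $O$ has two fixed points. At the one given by $E''=L_1\oplus L_2(-x)$, the tangent spaces of $O$ and of the Grassmannian have Euler classes
$$e_O(h)=h(h+z)^2(h+2z),\qquad e_{\mathrm{Gr}}(h)=h^3(h^2-z^2)^2(h^2-4z^2).$$
In the second step the Gysin class vanishes at the fixed point different from $V(-x)$. At $V'=V(-x)$ the same Euler class formulas hold with $h'=-h-z$, and the Gysin class restricts to $\xi\,e_{\mathrm{Gr}}(h')$. The contribution is
$$\frac{\xi\,e_{\mathrm{Gr}}(h')}{e_O(h)\,e_O(h')}=-\xi\,\frac{(h+2z)(h+3z)}{h}.$$
The other fixed point of the first step contributes the same expression with $h$ replaced by $-h$.

For $\xi=1$ the sum is $-10z$, which is nonzero since $g\geq2$. Over a point $x$ we have $z=0$ and $c_1(T_{\mathrm{Gr}})=\pm9h$, so the second sum is $-18h^2\ne0$. ∎

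### 3.3. Two identities

On $\mathcal Z_2$, let $T^{(1)},T^{(2)}$ be the functor $T_3$ at $x_1,x_2$. They commute by fusion. Applying $c$ in the two orders gives maps $a,b:T^{(1)}T^{(2)}\delta\to\delta[-16]$.

Let $\varepsilon:T_3T_3\to\mathrm{id}[-18]$ be induced by the symplectic form of $M$. Define $\varepsilon_\Delta:T^{(1)}T^{(2)}\to\mathrm{id}[-16]$ by restricting to the diagonal $\Delta\subset C^2$, applying $\varepsilon$, and applying the Gysin map of $\Delta$.

**Proposition 3.4.** *There are locally constant functions $\gamma,\kappa$ on $\mathcal Y$, with $\kappa$ nowhere zero, such that:*

1. *over $\mathbb C$, $\mathrm{at}_\delta=\gamma\cdot c^2|_{T_{\check{\mathfrak g}}\delta}$;*
2. *$a-b=\kappa\,\varepsilon_\Delta$.*

*Proof.* (1) By Lemma 3.2(2), $\operatorname{Hom}(T_{\check{\mathfrak g}}\delta,\delta[2])=H^0(\mathcal Y)$. So it suffices to show that $c^2|_{T_{\check{\mathfrak g}}\delta}$ is nonzero on each component.

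In the Satake category at a point $x$ one has $\operatorname{Ext}^2(\mathbf 1,W)=(W\otimes\check{\mathfrak g})^{\mathrm{SL}_6}$ [BF]. Hence $\eta_\xi$, for $\xi=c_1(T_{\mathrm{Gr}})$, factors through the summand $\check{\mathfrak g}\subset M\otimes M$. Now apply Lemma 3.3.

(2) Away from $\Delta$, both $a$ and $b$ are integration over $O\times O$. So $a-b$ comes from an element of $\operatorname{Hom}(j^*T_3T_3\delta,\psi[-18])$ on the diagonal. By Lemma 3.2(3), this element is $\kappa\varepsilon$ for a locally constant $\kappa$.

The kernel of $T_3$ is an unshifted constant sheaf whose cohomology lies in even degrees. So the fusion symmetry on $\Delta$ is the ordinary flip of $M\otimes M$. It acts by $-1$ on the invariant line, hence on $\eta_1$. Therefore $(a-b)|_\Delta\circ\eta_1=2c^2\eta_1$, which is nonzero on each component. ∎

## 4. Local freeness

In §§4, 5 and 7 we work over $\mathbb C$.

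**Proposition 4.1.** *If $\mathcal G$ is $\mathcal P$, $\mathcal P_*$ or $\operatorname{Cone}(\mathrm{can})$, then the cohomology sheaves of $\mathcal G^\natural$ are locally free.*

*Proof.* Regard $\underline\delta=(\delta\to\delta_*)$ as an object of the $\infty$-category of arrows. Lemma 3.1 gives $\operatorname{RHom}(T\underline\delta,\underline\delta)=\operatorname{RHom}(T\delta,\delta)$. So $c$ and the identity of Proposition 3.4(1) lift to $\underline\delta$. Pushing forward, we obtain that identity for each of the three objects $\mathcal G$.

Let $S\to\mathrm{Loc}$ be étale and affine, and put $\mathcal A=\mathcal G^\natural|_S$. Then $c$ is a class of degree one in
$$\operatorname{REnd}(\mathcal A)\otimes_{\mathcal O_S}R\Gamma(C,\mathcal M^\vee).$$
By (2.4), the second factor is a projective module in degree one. Hence $c=\sum u_i\otimes h_i$, with $u_i\in\operatorname{End}^0(\mathcal A)$ and $h_i\in H^1(C,\mathcal M^\vee)$.

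The restriction of $c^2$ to $\check{\mathfrak g}$ is therefore $\pm\sum u_iu_j\otimes h_{ij}$, where $h_{ij}$ is the image of $h_i\cup h_j$ in $H^2(C,\check{\mathfrak g}_\sigma^\vee)$. This group is zero by irreducibility. By (G3), the Atiyah class of $\mathcal A$ vanishes.

So the first jet triangle of $\mathcal A$ splits. The jet functor is exact, so every cohomology sheaf of $\mathcal A$ has a connection. These sheaves are coherent by (G2). A coherent sheaf with a connection on a smooth complex variety is locally free. ∎

## 5. The rank

**Proposition 5.1.** *For some irreducible $\sigma$, the complex $\operatorname{RHom}(\mathcal P,\mathcal F_\sigma)$ is concentrated in degree $n$ and has dimension $r$.*

Let $\mathcal Y_m\subset\mathcal Y$ be the quasi-compact open where every line subbundle $L_1\subset E$ satisfies $2\deg L_1-\deg E\le m$. Fix $m\ge6g-6$ with $\pi^{-1}(\mathcal U)\subset\mathcal Y_m$.

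### 5.1. The classical limit

Let $\Lambda$ be the derived fibre of $\pi^*T^*\mathcal X\to T^*\mathcal Y$ over the section $\mathrm d\,\mathrm{ev}$. Let $\Lambda_m$ be its part over $\mathcal Y_m$. Put $\mathcal L=K_{\mathcal Y}\otimes\pi^*K_{\mathcal X}^{-1/2}$.

The stack $\Lambda$ classifies $\Omega$-twisted maps from $C$ to $[(\phi+\mathfrak h^\perp)/H]$, where $\phi$ is the block subdiagonal identity. By row reduction, each element of $\phi+\mathfrak h^\perp$ is conjugate, by a unique element of $U$, to a unique matrix
$$\begin{pmatrix}0&-A&-B\\1&0&0\\0&1&0\end{pmatrix}.\tag{5.1}$$
So $\Lambda$ is the quasi-smooth stack of triples $(E,A,B)$, where $A$ and $B$ are sections of $\operatorname{End}E\otimes\Omega^2$ and $\operatorname{End}E\otimes\Omega^3$.

The Hitchin map is $\det(t^3+At+B)$. Let $A_0,B_0$ be the traceless parts. After a triangular change of coordinates, the components of this map are
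$$\operatorname{tr}A,\quad\operatorname{tr}B,\quad q_4=\operatorname{tr}A_0^2,\quad q_5=\operatorname{tr}A_0B_0,\quad q_6=\operatorname{tr}B_0^2.$$

**Lemma 5.2.** *The complex $R\Gamma(\Lambda_m,\mathcal L)$ is perfect over $\mathcal O(\mathrm{Hit})$. Its general derived fibre is $\mathbb C^r$ in degree zero.*

*Proof. Perfectness.* We use the weight argument of Teleman and Halpern-Leistner, as in [CW, §3.4]. Call a triple semistable if no destabilizing line subbundle of $E$ is preserved by $A$ and $B$. A line subbundle with $2\deg L_1-\deg E>6g-6$ is automatically preserved, so $\Lambda^{ss}\subset\Lambda_m$.

The complement is stratified by stacks $S_b$, for $0<b\le m$. On $S_b$, the maps $A,B$ preserve a subbundle $L_1$ for which $L=L_1^2\otimes(\det E)^{-1}$ has degree $b$. The normal complex of $S_b$ is
$$N_b=R\Gamma\big(C,[L^{-1}\to L^{-1}\Omega^2\oplus L^{-1}\Omega^3]\big),$$
with the bracket in degrees $-1,0$. It has rank $9(g-1)-b$.

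The local cohomology of $\mathcal L$ along $S_b$ has an exhaustive filtration whose graded pieces are shifts of $R\Gamma(S_b,\mathcal L\otimes\det N_b\otimes\operatorname{Sym}^kN_b)$, for $k\ge0$ [HL]. Push these forward to the stack of split triples. There the central $\mathbb G_m$ acts with weight $1$ on $L$. The weights are as follows.

- Functions along the fibres and $\operatorname{Sym}^kN_b$ have weights $\le0$.
- The line $\det N_b$ has weight $b-9(g-1)$.
- Each line $\det R\Gamma(\operatorname{ad}E\otimes\Omega^i)$ has weight $2b$. The Lie algebras $\mathfrak h$ and $\mathfrak g$ contain four and nine copies of $\mathfrak{sl}_2$. So $\mathcal L$ has weight $8b-9b=-b$.

All total weights are at most $-9(g-1)<0$, so the local cohomology vanishes. Thus $R\Gamma(\Lambda_m,\mathcal L)=R\Gamma(\Lambda^{ss},\mathcal L)$.

The classical truncation of $\Lambda^{ss}$ has a good moduli space that is proper over $\mathrm{Hit}$ [Sch, 2.8.1.2 and 2.8.1.4; CW, §3.2]. To match the formulation there with a single twisting bundle, multiply $A$ by a nonzero 1-form. This is a closed immersion preserving semistability. Since $\Lambda$ is quasi-smooth, $\mathcal L$ has bounded coherent cohomology, and perfectness follows.

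*The general fibre.* The following count is of the type studied in [HLM]. For a general point of $\mathrm{Hit}$, the section $q_4q_6-q_5^2$ of $\Omega^{10}$ has $20(g-1)$ simple zeros. Away from them, $\mathrm{PGL}_2=\mathrm{SO}_3$ acts simply transitively on pairs $(A_0,B_0)$ with the given Gram matrix.

At a simple zero the Gram matrix is nonzero. After a local linear change of the pair, we may assume that $\operatorname{tr}A_0^2$ is a unit and diagonalize $A_0$. The off-diagonal entries $u,v$ of $B_0$ then give the stack $[\{uv=\varpi\}/\mathbb G_m]$ over the disc, where $\varpi$ is a uniformizer. It has exactly two sections, according as $u$ or $v$ is a unit. Near each section it maps isomorphically to the disc.

So the derived fibre consists of $2^{20(g-1)}$ reduced points without automorphisms. They are semistable, since $A$ and $B$ generically have no common invariant line. ∎

### 5.2. Proof of Proposition 5.1

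Let $\mathsf R$ be the global de Rham complex of $L\pi^*\mathsf D$ on $\mathcal Y_m$, with differential $\nabla-\mathrm d\,\mathrm{ev}\wedge$. Compute it on the Čech nerve of a $\mathbb G_m$-equivariant smooth affine cover. The eigensheaves are $*$-extended from $\mathcal U$. So for an oper $\chi$ with eigensheaf $\mathcal F_\sigma$, (G4) gives
$$\operatorname{RHom}(\mathcal P,\mathcal F_\sigma)=(\mathsf R\otimes^L_{\mathcal O(\mathrm{Op})}\mathbb C_\chi)[d-n].\tag{5.2}$$

*The order filtration.* Let $F_k\mathsf R$ consist of the $i$-forms with coefficients of order at most $k+i$, for all $i$. The tangent complexes $T_{\mathcal X}$ and $T_{\mathcal Y}$ have Tor-amplitude $[-1,0]$. So does $N=\operatorname{Cone}(T_{\mathcal Y}\to\pi^*T_{\mathcal X})$. Their symmetric powers are therefore uniformly bounded below on $\mathcal Y_m$.

It follows that $F$ is exhaustive and that $F_k\mathsf R$ lies in degrees $\ge-k-\text{const}$. Hence acyclicity can be tested on graded pieces.

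The associated graded is the Koszul complex computing
$$\operatorname{RHom}_{\operatorname{Sym}T_{\mathcal Y}}\big(\mathcal O,\operatorname{Sym}\pi^*T_{\mathcal X}\otimes\pi^*K_{\mathcal X}^{-1/2}\big).$$
The natural map $K_{\mathcal Y}[-d]\otimes^L_{\operatorname{Sym}T_{\mathcal Y}}(-)\to R\mathcal Hom_{\operatorname{Sym}T_{\mathcal Y}}(\mathcal O,-)$ is an isomorphism on each $\operatorname{Sym}T_{\mathcal Y}\otimes\operatorname{Sym}^kN$. These are the graded pieces of an exhaustive filtration of $\operatorname{Sym}\pi^*T_{\mathcal X}$ that is uniformly bounded below. So the map is an isomorphism on that module too, and
$$\operatorname{gr}^F_k\mathsf R=R\Gamma(\mathcal Y_m,\operatorname{Sym}^{k+d}N\otimes\mathcal L)[-d].\tag{5.3}$$

*The Kazhdan filtration* (compare [FR] for the Whittaker period). Decompose $\mathsf R=\bigoplus_w\mathsf R_w$ under $\mathbb G_m$, with $\mathrm{ev}$ of weight one. The operator $\nabla$ preserves $F_k\mathsf R_w$, while $\mathrm d\,\mathrm{ev}\wedge$ maps it to $F_{k-1}\mathsf R_{w+1}$. Hence
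$$F'_i\mathsf R=\bigoplus_wF_{i-w}\mathsf R_w$$
is an exhaustive filtration by subcomplexes, compatible with $\mathcal O(\mathrm{Op})$. Its associated graded is the same Koszul complex, with the zero section replaced by $\mathrm d\,\mathrm{ev}$. The argument for (5.3) gives
$$\operatorname{gr}^{F'}\mathsf R=R\Gamma(\Lambda_m,\mathcal L)[-d].\tag{5.4}$$

We claim that $F'_i\mathsf R$ is acyclic for $i\ll0$. Push (5.3) forward to $\mathrm{Bun}_{\mathrm{PGL}_2}$. Functions along the fibres are built from $\operatorname{Lie}(U)^\vee$, of weights $1,2$. The complex $N$ is built from $\mathfrak g/\mathfrak h$, of weights $0,1,2$. So there is $w_0$ such that $\operatorname{gr}^F_k\mathsf R_w$ is acyclic unless $k\ge-d$ and $w\ge w_0$.

The filtration induced by $F$ on $F'_i\mathsf R$ has graded pieces $\bigoplus_{w\le i-k}\operatorname{gr}^F_k\mathsf R_w$. All of them are acyclic when $i<w_0-d$. This proves the claim.

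By (5.4), Lemma 5.2 and the graded Nakayama lemma, the Rees module of $(\mathsf R,F')$ has finitely generated total cohomology over the Rees ring of $\mathcal O(\mathrm{Op})$. That ring is a polynomial ring, so the Rees module is perfect. The locus where it is a rank $r$ bundle in degree $d$ is open, nonempty and $\mathbb G_m$-stable. It therefore meets the fibre $\mathrm{Op}$ over Rees parameter $1$. Now apply (5.2). ∎

By Propositions 4.1 and 5.1 and connectedness of $\mathrm{Loc}$, we obtain:

**Corollary 5.3.** *The complex $\mathcal P^\natural$ is a vector bundle of rank $r$ in degree $-n$. For every irreducible $\sigma$, the complex $P(\sigma)$ has dimension $r$ and lies in degree $-n$.*

## 6. The Clifford action

Let $P$ be either the bundle $\mathcal P^\natural[-n]$ or, in positive characteristic, $P(\sigma)[-n]$. In the second case assume that $P$ is a vector space of dimension $r$. Write $P=P^+\oplus P^-$ according to the components of $\mathcal Y$. Put $\mathsf H=H^1(C,\mathcal M^\vee)(1/2)$, with its nondegenerate symmetric form.

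**Proposition 6.1.** *The map $c$ induces an isomorphism $\operatorname{Cl}(\mathsf H^\vee)\cong\mathcal End(P)$, for a nonzero multiple of the form. The space $\mathsf H^\vee$ acts by odd operators. Over $\mathbb F_q$, the map $\mathsf H^\vee\to\operatorname{End}(P)$ commutes with Frobenius.*

*Proof.* In positive characteristic, use
$$R\Gamma_c(\mathcal X,T_M\mathcal P\otimes\mathcal F_\sigma)=R\Gamma_c(\mathcal X,\mathcal P\otimes T_M\mathcal F_\sigma)=P(\sigma)\otimes\mathcal M.$$
In both cases $c$ gives an element $\sum u_i\otimes h_i$ of $\mathcal End(P)\otimes\mathsf H$, where we take $h_i$ to be a local orthonormal basis. The $u_i$ are odd. Over $\mathbb F_q$ this element is Frobenius-invariant, because $c$ is a trace map.

The Künneth class of $\varepsilon_\Delta$ is a nonzero multiple of $\sum h_i\otimes h_i$, by Poincaré duality. Proposition 3.4(2) therefore reads
$$u_iu_j+\epsilon\,u_ju_i=\kappa'\delta_{ij}.$$
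Here $\epsilon=\pm1$ is a fixed Koszul sign, and $\kappa'$ acts by a nonzero constant on each of $P^\pm$.

Taking $i=j$ shows that $\epsilon=1$ and $2u_i^2=\kappa'$. So $u_i$ is an invertible odd operator commuting with $\kappa'$, and the two constants agree. These are the Clifford relations. Since $\mathsf H$ has rank $40(g-1)$, its Clifford algebra is fibrewise a matrix algebra of size $r$. Hence the action map is an isomorphism. ∎

Corollary 5.3 and Proposition 6.1 prove **Theorem B**.

## 7. A nonzero cup product

This section determines the power of $q$ in Theorem A.

Let $\pi_0$ be the projection to $\mathcal X$ from the smooth stack $\mathrm{ev}^{-1}(0)/\mathbb G_m$, which has dimension $d-2$. The skyscraper quotient of $\beta_*\mathbf 1$ gives a map $\mathcal P\to\pi_{0!}\mathbf 1\langle d-2\rangle$. Cup product and trace then give
$$\mathcal P\otimes\mathcal P\to\mathbf 1\langle2n\rangle.\tag{7.1}$$
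This pairing is defined over any base. By §2, the induced map $\mathcal P\to\mathbb D\mathcal P$ is a nonzero multiple of $\mathrm{can}$.

Combine (7.1) with the duality pairing $\mathcal F_\sigma\otimes\mathcal F_{\sigma^\vee}\to\mathbf 1\langle2n\rangle$ and integrate over $\mathcal X$. This gives
$$P(\sigma)\otimes P(\sigma^\vee)\to\mathbf 1\langle2n\rangle.\tag{7.2}$$

**Lemma 7.1.** *The map $\mathrm{can}^\natural$ is nonzero.*

*Proof.* Call a complex on $\mathcal X$ *negligible* if, on smooth charts, every coherent subquotient of its cohomology has singular support consisting of Higgs fields with reducible characteristic polynomial. This condition on Higgs fields is closed, and negligible complexes are stable under colimits and shifts.

*Step 1: if $\mathrm{can}^\natural=0$, then $\mathrm{can}$ factors through a negligible complex.* Consider the smooth stack of subsheaves $V'\subset V$ of rank between 1 and 5, up to twist. Its projection $\bar p$ to $\mathcal X$ is proper on each component. The map $\bar q:(V'\subset V)\mapsto(V',V/V')$ is smooth.

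By Kashiwara's estimate for proper direct images, the singular support of $\bar p_*\bar q^!\mathcal G$ consists of Higgs fields preserving some $V'$. So the localizing subcategory $\mathcal E$ generated by these objects is negligible. Its right orthogonal is killed by $\bar q_*\bar p^!$. Restricting to the locus where $V/V'$ is locally free shows that this orthogonal is cuspidal.

Choose a triangle $\mathcal G'\to\mathcal P_*\to\mathcal G''$ with $\mathcal G'\in\mathcal E$ and $\mathcal G''\in\mathcal E^\perp$. If $\mathrm{can}^\natural=0$, then $\mathcal P\to\mathcal G''$ is zero by (G1). So $\mathrm{can}$ factors through $\mathcal G'$.

*Step 2: the image of $H^0(\mathrm{can})$ is not negligible.* Let $\mathcal Y^s$ be the locus where $E$ is stable. On it, $V_\bullet$ is the Harder–Narasimhan filtration. Take the open set of bundles whose Harder–Narasimhan polygon lies on or below this one. Remove those having this polygon and a strictly semistable graded piece. Call the resulting open set $\mathcal X^\circ$.

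Then $\pi^{-1}(\mathcal X^\circ)=\mathcal Y^s$. Let $\mathbb G_m^2$ rescale the identifications. The map $\mathcal Y^s/\mathbb G_m^2\to\mathcal X^\circ$ is a closed immersion, because the moduli space of stable bundles is separated.

The two traces define a smooth equivariant map $\mathcal Y^s\to\mathbb A^2$. By §2, the image of $\mathrm{can}$ on $\mathcal X^\circ$ is the delta module of its zero locus. This is the locus of bundles $E\otimes(\Omega\oplus\mathcal O\oplus\Omega^{-1})$ with $E$ stable. Its conormal spaces contain all the matrices (5.1), since their diagonal blocks vanish.

Take $A=0$, and take $B$ traceless with $\det B$ having a simple zero. This is possible because $H^1(\operatorname{ad}E\otimes\Omega^3(-2x))=0$. The characteristic polynomial is $t^6+\det B$, which is irreducible by Eisenstein's criterion. ∎

**Proposition 7.2.** *The pairing (7.2) is nonzero for every irreducible $\sigma$.*

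*Proof.* We have $\operatorname{RHom}(\mathcal F_\sigma,\mathcal P_*)=\operatorname{RHom}(\mathcal P,\mathcal F_{\sigma^\vee})$. By (2.3), $\mathcal P_*^\natural$ is therefore also a vector bundle in degree $-n$. So $\mathrm{can}^\natural$ is a nonzero map of vector bundles. It has constant rank, by Proposition 4.1 applied to the cone. Hence
$$P(\sigma)\to R\Gamma_c(\mathbb D\mathcal P\otimes\mathcal F_\sigma)$$
is nonzero for every $\sigma$. It remains to show that cup product pairs the target perfectly with $P(\sigma^\vee)$.

Let $\mathcal F$ be a simple summand of an eigensheaf, and let $\mathcal G$ be as in (G2). The cup product of $R\Gamma_c(\mathcal G\otimes\mathbb D\mathcal F)$ with $R\Gamma_c(\mathbb D\mathcal G\otimes\mathcal F)$ amounts to a natural map
$$\operatorname{RHom}(\mathcal G,\mathcal F)^\vee\to\operatorname{RHom}(\mathcal F,\mathcal G)[2n].$$
By (2.3) both sides are the same corepresentable functor of $\mathcal G$. By Yoneda's lemma the map is multiplication by an element of $\operatorname{End}(\mathcal F)=\mathbb C$.

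Take $\mathcal G=i_!\mathbb C$, where $i$ is a general point of the support of $\mathcal F$. There $\mathcal F$ is lisse and nonzero, by (G1). After composing with $i_!\mathbb C\to i_*\mathbb C$, the cup product becomes the duality between the stalks of $\mathcal F$ and $\mathbb D\mathcal F$. So the scalar is nonzero. ∎

## 8. Positive characteristic

**Proposition 8.1.** *There is $p_0(g)$ such that the following holds for every curve of genus $g$ over $\overline{\mathbb F}_p$ with $p>p_0(g)$, and every irreducible $\sigma$ with trivial determinant. The complex $P(\sigma)$ has dimension $r$ and lies in degree $-n$, and (7.2) is nonzero.*

*Proof. Step 1: a kernel independent of $\sigma$.* Choose a scheme $\mathsf B$ of finite type over $\mathbb Z[1/\ell]$ carrying a family in which every curve of genus $g$ occurs as a geometric fibre. Fix one large $e$ for each component of $\mathcal X$.

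Let $\mathcal K$ be the $!$-pushforward of $\psi$ to $\mathcal U'\times C^e$ from the stack of chains of elementary modifications $V^0\subset\dots\subset V^e=V$ with $V^0\in\mathcal N$. Like $\mathcal P$, it has a homogeneous form. So it is defined over $\mathsf B$, compatibly with base change. By (2.1), a shift of $\varrho^*\mathcal F_\sigma$ is the $S_e$-invariant summand of
$$\mathcal S_\sigma=\mathrm{pr}_{\mathcal U',*}(\mathcal K\otimes\sigma^{\boxtimes e}).$$

Write $\mathcal U'=[Z/\mathrm{GL}_N]$ with $Z$ a scheme of finite type over $\mathsf B$. Let $\mathcal K_1$ be the $!$-pushforward of $\varrho^*\mathcal P\otimes\mathcal K$ from $Z\times C^e$ to $C^e$.

A constructible complex is universally locally acyclic (ULA) over a dense open subset of the base [De]. So $\mathsf B$ has a finite stratification by regular schemes over which $\mathcal K$ and $\mathcal K_1$ are ULA. Choose $p_0(g)\geq 3$ so that all strata are smooth over $\mathbb Z$ at the primes $p>p_0(g)$. This choice does not involve $\sigma$.

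*Step 2: lifting the eigensheaf.* Lift the given curve, within its stratum, to $W(\overline{\mathbb F}_p)$. Let $\mathfrak o$ be the integral closure of this ring in an algebraic closure of its fraction field, and let $\jmath$ denote the inclusion of the generic fibre. The local system $\sigma$ lifts to $C_{\mathfrak o}$. Its generic fibre $\sigma_\eta$ is irreducible, since specialization of fundamental groups is surjective.

Over $\mathfrak o$, the functor $\jmath_*$ is an equivalence from constructible complexes on the generic fibre to ULA complexes [HS, Theorem 4.1]. Put $\mathcal F_{\mathfrak o}=\jmath_*\mathcal F_{\sigma_\eta}$. The complex $\mathcal S_\sigma$ is ULA, being a proper pushforward of a ULA complex. So a shift of $\varrho^*\mathcal F_{\mathfrak o}$ is a summand of it.

The Springer sheaf is also ULA, so its symmetrizing idempotent extends over $\mathfrak o$. On the special fibre this extension is again the symmetrizing idempotent. Indeed, this holds where the $e$ points are distinct, and the Springer sheaf is an intermediate extension from that locus. Since $\varrho$ is smooth with connected fibres, (2.1) now shows that the special fibre of $\mathcal F_{\mathfrak o}$ is $\mathcal F_\sigma$.

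*Step 3: constancy.* The complex
$$R\Gamma_c(Z/\mathfrak o,\varrho^*\mathcal P\otimes\mathcal S_\sigma)=R\Gamma(C^e/\mathfrak o,\mathcal K_1\otimes\sigma^{\boxtimes e})$$
has constant cohomology sheaves on $\operatorname{Spec}\mathfrak o$. The same holds with $\mathcal U'$ in place of $Z$, by the Leray spectral sequence for $\mathcal U'\to B\mathrm{GL}_N$.

Since $\varrho$ is smooth and projective, $\mathbf 1$ is a summand of $\varrho_*\mathbf 1$. Hence $R\Gamma_c(\mathcal U/\mathfrak o,\mathcal P\otimes\mathcal F_{\mathfrak o})$ has constant cohomology sheaves. Its fibres are $P(\sigma)$ and $P(\sigma_\eta)$.

The duality pairing of eigensheaves extends over $\mathfrak o$ because $\jmath_*\mathbf 1=\mathbf 1$. On each component of the special fibre it is a multiple of the duality pairing, by simplicity. So (7.2) extends to a pairing of constant sheaves, and its nonvanishing passes to the special fibre.

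Finally, identify the fraction field of $\mathfrak o$ with $\mathbb C$. By the comparison theorem and the Riemann–Hilbert correspondence, Corollary 5.3 and Proposition 7.2 apply to $\sigma_\eta$. ∎

### Proof of Theorem A

Let $\sigma$ be the parameter of $\Pi$ [Laf], and put $P=H^{-n}P(\sigma)$. By Propositions 8.1 and 6.1,
$$\operatorname{End}(P)\cong\operatorname{Cl}(\mathsf H^\vee)\cong\textstyle\bigwedge^\bullet\mathsf H^\vee$$
as Frobenius modules. The space $\mathsf H$ is pure of weight zero. So all Frobenius eigenvalues on $P$ have the same absolute value $\lambda(\sigma)$.

The complex $\mathcal P\otimes\mathcal F_\sigma$ has weights $\le0$. Deligne's bound, extended to stacks in [Sun], gives $\lambda(\sigma)\le q^{-n/2}$, and likewise for $\sigma^\vee$. The pairing (7.2) is nonzero and takes values in $\overline{\mathbb Q}_\ell(n)$. On each component it commutes with Frobenius up to a scalar of absolute value one, because both eigensheaves are simple and pure of weight zero. Hence $\lambda(\sigma)\lambda(\sigma^\vee)=q^{-n}$, and so $\lambda(\sigma)=q^{-n/2}$.

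Let $\tau$ act by $\pm1$ on $P^\pm$, and put $\Phi=\tau\,\mathrm{Fr}$. Conjugation by $\Phi$ acts on $\mathsf H^\vee$ by $-\mathrm{Fr}$. Using (2.4) and the self-duality of $\mathsf H$, we get
$$|\operatorname{tr}\Phi|^2=q^{-n}\operatorname{tr}(\Phi)\operatorname{tr}(\Phi^{-1})=q^{-n}\det(1-\mathrm{Fr}\mid\mathsf H^\vee)=q^{-35(g-1)}L(\tfrac12,\Pi,\wedge^3).$$

On $\mathcal Y$ we have $\deg V=3\deg E$, so $\tau$ cancels the sign in (2.2). The trace formula [Sun] therefore gives
$$\operatorname{tr}\Phi=\pm\,q^{17(g-1)/2}\,q^{10(g-1)}\,\mathsf P(f).$$
Thus $q^{37(g-1)}|\mathsf P(f)|^2=q^{-35(g-1)}L(\frac12,\Pi,\wedge^3)$, which is the theorem. ∎

## References

- [BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*.
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).
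- [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
- [CW] K. Chen, Z. Wang, *Gross–Prasad conjecture in geometric Langlands*, arXiv:2610.36377.
- [De] P. Deligne, SGA 4½, *Théorèmes de finitude*, Théorème 2.13.
- [FGKV] E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, *Geometric realization of Whittaker functions and the Langlands conjecture*, JAMS 11 (1998).
- [FGV] E. Frenkel, D. Gaitsgory, K. Vilonen, *On the geometric Langlands conjecture*, JAMS 15 (2002).
- [FR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, JAMS (2025).
- [Ga] D. Gaitsgory, *On a vanishing conjecture appearing in the geometric Langlands correspondence*, Ann. of Math. 160 (2004).
- [GaR] D. Gaitsgory, S. Raskin, *Geometric Langlands in positive characteristic from characteristic zero*, arXiv:2508.02237.
- [GLC] D. Gaitsgory, S. Raskin et al., *Proof of the geometric Langlands conjecture I–V* (part I: arXiv:2405.03599).
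- [GR] D. Ginzburg, S. Rallis, *The exterior cube L-function for GL(6)*, Compositio Math. 123 (2000).
- [HL] D. Halpern-Leistner, *Derived Θ-stratifications and the D-equivalence conjecture*, arXiv:2010.01127.
- [HLM] T. Hameister, Z. Luo, B. Morrissey, *Relative Dolbeault geometric Langlands via the regular quotient*, arXiv:2409.15691.
- [HS] D. Hansen, P. Scholze, *Relative perversity*, Comm. AMS 3 (2023).
- [JLX] D. Jiang, Z. Li, G. Xi, *The uniqueness of the Ginzburg–Rallis model: the non-Archimedean case*, arXiv:2305.19281.
- [JSZ] D. Jiang, B. Sun, C.-B. Zhu, *Uniqueness of Ginzburg–Rallis models: the Archimedean case*, arXiv:0903.1411.
- [La] G. Laumon, *Transformation de Fourier homogène*, Bull. SMF 131 (2003); Séminaire Bourbaki, exposé 906.
- [Laf] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).
- [LW] S. Liu, Z. Wang, *Higher period integrals and derivatives of L-functions*, arXiv:2504.00275.
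- [PWZ] A. Pollack, C. Wan, M. Zydor, *A $G_2$-period of a Fourier coefficient of an Eisenstein series on $E_6$*, arXiv:1804.07227.
- [Sch] A. Schmitt, *Geometric invariant theory and decorated principal bundles*, EMS, 2008.
- [Sun] S. Sun, *L-series of Artin stacks over finite fields*, Algebra Number Theory 6 (2012).
- [Wan] C. Wan, *Multiplicity one theorem for the Ginzburg–Rallis model: the tempered case*, Trans. AMS 371 (2019).
- [WZ] C. Wan, L. Zhang, *Periods of automorphic forms associated to strongly tempered spherical varieties*, arXiv:2102.03695.
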